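\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ps}{\mathsf{p}}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{The asymptotic sieve at a fixed level of distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

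\begin{abstract}
For a sequence with level of distribution $x^{1-\delta}$, Selberg's sieve bounds the number of primes by $2/(1-\delta)$ times the expected number. We show that for small $\delta$ the best possible constant is $2+\exp(-\Theta(1/\delta))$. More generally, Bombieri's formula for the distribution of almost-primes in a sequence of level $x^{1-o(1)}$ remains valid at the level $x^{1-\delta}$, with an error that is exponentially small in $1/\delta$. In contrast, the largest possible error in his formula for the generalized von Mangoldt function $\Lambda_k$ is $\delta^{k-1+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that for each large $x$ we are given a sequence $\CA=(a_n)$ of non-negative numbers supported on $x/2<n\le x$. For squarefree $d$ we write
\[
\sum_{d\mid n}a_n=g(d)X+\Delta_d ,
\]
where $X=X(x)>0$, and $g$ is a fixed multiplicative function with $0\le g(p)<1$ and
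\begin{equation}\label{ax1}
\sum_{p\le y}g(p)\log p=\log y+O(1).
\end{equation}
Let $0<\delta<1/2$ be fixed. We say that $\CA$ lies in the class $\CS(\delta)$ if it has level of distribution $x^{1-\delta}$, in the sense that
\begin{equation}\label{ax2}
\sum_{d\le x^{1-\delta}}\mu^2(d)|\Delta_d|=o\Big(\frac{X}{\log x}\Big),
\end{equation}
and if squares of large primes are negligible:
\begin{equation}\label{ax3}
\sum_{p\ge x^\eta}\ \sum_{p^2\mid n}a_n=o\Big(\frac X{\log x}\Big)\qquad\text{for each fixed }\eta>0.
\end{equation}
The primes in $\CA$ are measured by
\[
\theta=\theta(x)=\frac{\log x}{HX}\sum_p a_p,\qquad\text{where}\quad H=\prod_p\frac{1-g(p)}{1-1/p}.
\]

In natural examples one expects that $\theta\to1$. Selberg's sieve and the linear sieve both give
\begin{equation}\label{classical}
\theta\le \frac{2}{1-\delta}+o(1)
\end{equation}
(see \cite[Chapters 7 and 12]{opera}). Selberg \cite{selberg} observed that the sequences $1\pm\lambda(n)$, with $\lambda$ the Liouville function, satisfy these hypotheses for every $\delta>0$, although $\theta$ tends to $0$ or $2$ for them. Bombieri \cite{bombieri} showed that, for sequences that are well distributed for \emph{every} $\delta>0$, the number $\theta$ determines the distribution of all almost-primes. Products of an odd number of primes occur with $\theta$ times their expected frequency, and products of an even number with $2-\theta$ times theirs. In particular, for $k\ge2$ he obtained an asymptotic formula for $\sum a_n\Lambda_k(n)$, where $\Lambda_k=\mu*\log^k$. A second proof was given by Friedlander and Iwaniec \cite{FI}.

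What can be deduced when $\delta$ is fixed? This question was taken up by Ford \cite{ford}, who showed that the asymptotic formula for $\Lambda_k$ can fail at every fixed level. The discrepancy in his examples is smaller than $\exp(-c/\delta^2)$, whereas the errors in \eqref{classical} and in Bombieri's argument are powers of $\delta$. More recently, Ford and Maynard \cite{FM} studied the optimal bounds for primes that follow from given Type I and Type II information. When there is no Type II information, the basic quantity is
\[
U(\delta)=\sup_{\CA\in\CS(\delta)}\ \limsup_{x\to\infty}\theta(x).
\]
The results above give $2\le U(\delta)\le2/(1-\delta)$, and we are not aware of any sharper general bounds. The linear sieve is optimal when nothing is known about the size of the integers being sifted, so one might guess that the upper bound is the truth. In fact it is very far from the truth.

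\begin{mainthm}\label{thm-primes}
There are absolute constants $c,C>0$ such that, for all sufficiently small $\delta$,
\[
2+e^{-C/\delta}\le U(\delta)\le 2+e^{-c/\delta}.
\]
\end{mainthm}

Bombieri's description of the almost-primes holds with the same accuracy. Let $\Sigma_r$ be the simplex of vectors $\bv\in[0,1]^r$ with $v_1+\cdots+v_r=1$, and for a function $F$ on $\Sigma_r$ put
\[
\CM(F)=\int_{\Sigma_r}F(\bv)\frac{\dee v_1\cdots\dee v_{r-1}}{v_1\cdots v_r}.
\]

\begin{mainthm}\label{thm-almost}
Fix $r\ge2$ and $0<\eps<1$. There is a constant $c=c(r,\eps)>0$ such that the following holds when $\delta$ is small enough in terms of $r$ and $\eps$. Let $\CA\in\CS(\delta)$. Let $F$ be a function on $\Sigma_r$ that is bounded by $1$, has Lipschitz constant at most $1$, and vanishes when $\min v_i<\eps$. Then, for all large $x$,
\[
\frac{\log x}{HX}\sum_n a_n\sum_{n=p_1\cdots p_r}F\Big(\frac{\log p_1}{\log n},\dots,\frac{\log p_r}{\log n}\Big)
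=\theta_r\,\CM(F)+O_{r,\eps}(e^{-c/\delta}),
\]
where $\theta_r=\theta$ if $r$ is odd, and $\theta_r=2-\theta$ if $r$ is even.
\end{mainthm}

The left side is non-negative when $F\ge0$. Taking $r$ even, we see from the lower bound in Theorem \ref{thm-primes} that the error term is best possible apart from the value of $c$. The exclusion of small prime factors matters, as our last result shows. Put
\[
T_k(\delta)=\sup_{\CA\in\CS(\delta)}\ \limsup_{x\to\infty}\bigg|\frac{1}{kHX(\log x)^{k-1}}\sum_n a_n\mu^2(n)\Lambda_k(n)-1\bigg| .
\]

\begin{mainthm}\label{thm-Lambda}
Fix $k\ge2$. For all sufficiently small $\delta$,
\[
\Big(\frac{\delta}{\log(1/\delta)}\Big)^{k-1}\ll_k T_k(\delta)\ll_k\delta^{k-1}.
\]
\end{mainthm}

Like Bombieri, we work with convolutions $\Lambda_{m_1}*\cdots*\Lambda_{m_s}$, but we take the total weight $K=m_1+\cdots+m_s$ as large as a small multiple of $1/\delta$. The sum of such a convolution over $\CA$ can be evaluated with a saving of about $(K\delta)^{K-s}$, which is useful only when $s$ is well below $K$. The main observation is that suitable combinations of primes and almost-primes involve no other convolutions. For instance, Theorem \ref{thm-primes} rests on the fact that the symmetric polynomial $\sum_{i<j}y_i^ky_j^k$, which has degree $2k$, is a combination of products of at most $k$ elementary symmetric polynomials. The examples behind the lower bounds use Liouville-like functions of the kind introduced in \cite{FM}, and the logarithmic identity on which they depend also underlies the construction in \cite{ford}.

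We leave two questions open. We have not determined whether $\delta\log(U(\delta)-2)$ has a limit as $\delta\to0$. Also, we have made no effort to obtain good numerical constants, so that our results say nothing about moderate levels such as $x^{2/3}$.

\section{The class $\CS(\delta)$ and the functions $E_m$}

This section sets up a way of comparing $\CA$ with the integers, and states the main estimate. Implied constants are absolute unless we indicate otherwise. The rate of decay of a term $o(1)$ as $x\to\infty$ may depend on $\CA$ and on all fixed parameters. We write
\[
u(n)=\frac{\log n}{\log x}.
\]
Given $0<\eta\le\delta$, we call an integer \emph{rough} if it is squarefree and has no prime factor below $x^\eta$. Let $\CB\in\CS(\delta)$ be the sequence equal to $1$ on $(x/2,x]$, for which $X=x/2$, $g(d)=1/d$ and $H=1$.

\begin{dfn}
For a function $f$ on the squarefree integers, which may depend on $x$, we put
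\[
\langle f\rangle_\CA=\frac{\log x}{HX}\sum_{n\ \text{rough}}a_nf(n),\qquad
\|f\|=\limsup_{\eta\to0}\ \limsup_{x\to\infty}\big|\langle f\rangle_\CA-\langle f\rangle_\CB\big| .
\]
\end{dfn}

Thus $\|\cdot\|$ is a seminorm, depending on $\CA$. In Sections 2--6, all arithmetic functions and their Dirichlet convolutions are restricted to squarefree integers.

From \eqref{ax1} we have $g(p)\ll_g1/\log p$, and partial summation gives
\begin{equation}\label{mertens}
\sum_{y\le p<z}g(p)=\log\frac{\log z}{\log y}+O_g\Big(\frac1{\log y}\Big),\qquad
\prod_{p<z}(1-g(p))=\frac{e^{-\gamma}H}{\log z}\Big(1+O_g\Big(\frac1{\log z}\Big)\Big).
\end{equation}
We may therefore use the linear sieve \cite{iwaniec} (see also \cite[Chapters 11 and 12]{opera}), in the following form. Fix $s\ge1$, and sift the multiples of a squarefree $d$ by any set $\mathcal P$ of primes $p<z$ not dividing $d$. As $z\to\infty$, the total weight that remains is
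\begin{equation}\label{linear}
g(d)X\prod_{p\in\mathcal P}(1-g(p))\,\big(1+O(e^{-s})+o(1)\big)+O\Big(\sum_{b\le z^s}\mu^2(db)|\Delta_{db}|\Big),
\end{equation}
uniformly in $d$ and $\mathcal P$.

Fix $0<w\le\delta$. For rough $d\le x^{1-2\delta}$, let $S(d,w)$ be the sum of $a_n$ over those multiples $n$ of $d$ whose prime factors below $x^w$ all divide $d$. We apply \eqref{linear} with $z=x^w$ and $s=\delta/w$. Note that $\prod_{p\mid d}(1-g(p))=1+o(1)$, and that an integer up to $x$ has at most $2^{1/\eta}$ rough divisors. Hence \eqref{ax2} and \eqref{mertens} give
\begin{equation}\label{sifted}
\frac{\log x}{HX}S(d,w)=\frac{e^{-\gamma}}{w}g(d)\big(1+O(e^{-\delta/w})\big)+\epsilon_d,\qquad\text{where}\quad\sum_d|\epsilon_d|=o(1).
\end{equation}
In particular $\langle1\rangle_\CA\ll1/\eta$ for large $x$. It follows that $\|f\|$ is unchanged if $f$ is altered by a quantity which, for each fixed $\eta$, is $o(1)$ uniformly on the rough integers in $(x/2,x]$.

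For $m\ge0$ define
\[
E_m=\frac{\mu*u^m}{m!}=\frac{\Lambda_m}{m!(\log x)^m}.
\]
The function $E_1$ equals $u$ on the primes and vanishes elsewhere. For real $t$ we write $f^{[t]}(n)=f(n)e^{itu(n)}$, so that $(f_1*f_2)^{[t]}=f_1^{[t]}*f_2^{[t]}$. The upper bound in Theorem \ref{thm-primes} needs only part (a) of the next proposition, with all $t_j=0$.

\begin{prop}\label{prop}
There is an absolute constant $C_0\ge1$ with the following property. Let $\delta$ be sufficiently small, and let $\CA\in\CS(\delta)$. Let $m_1,\dots,m_s$ be positive integers with sum $K\le1/\delta$, let $t_1,\dots,t_s$ be real, and put
\[
\kappa=K\delta,\qquad W=E_{m_1}^{[t_1]}*\cdots*E_{m_s}^{[t_s]}.
\]
\begin{enumerate}
\item[(a)] We have
\[
(K-1)!\,\|W\|\ll\delta^{-8}e^{3\kappa K}(C_0\kappa)^{K-s}.
\]
\item[(b)] Suppose that $|t-t'|\ge K/10$, and that each of $E_1^{[t]}$ and $E_1^{[t']}$ occurs at least $\ell$ times among the factors of $W$. Then the bound in \textup{(a)} may be multiplied by $e^{-\ell/500}$.
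\end{enumerate}
\end{prop}

\section{Two sieve lemmas}

The first lemma removes the convolutions that contain a long smooth variable. This step is as in \cite{bombieri} and \cite{FI}.

\begin{lem}\label{lem:typeI}
Let $\CA\in\CS(\delta)$. For $1\le j\le s$ let $f_j=(\mu*G_j(u))^{[t_j]}$, where $G_j$ is continuous on $[0,1]$ and $t_j$ is real. If one of the $G_j$ vanishes on $[0,2\delta]$, then $\|f_1*\cdots*f_s\|=0$.
\end{lem}

\begin{proof}
Suppose that $G_1$ vanishes on $[0,2\delta]$, and put $G(v)=G_1(v)e^{it_1v}$. The convolution is $f=\beta*G(u)$, where $\beta=\mu^{[t_1]}*f_2*\cdots*f_s$. For rough $n\in(x/2,x]$ we have $u(n)=1+o(1)$, and so
\[
f(n)=\sum_{d\mid n}\alpha(d)+o(1),\qquad\text{where}\quad\alpha(d)=\beta(d)G(1-u(d)).
\]
The coefficient $\alpha(d)$ vanishes for $d>x^{1-2\delta}$, and $\alpha(d)\ll_f(2s)^{\omega(d)}$. By \eqref{ax3} we may restore the integers divisible by the square of a prime $p\ge x^\eta$. Then \eqref{sifted} with $w=\eta$ gives
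\[
\langle f\rangle_\CA=\frac{e^{-\gamma}}\eta\sum_{d\ \text{rough}}\alpha(d)g(d)+O_f\big(\eta^{-2s-1}e^{-\delta/\eta}\big)+o(1).
\]
If $d=p_1\cdots p_l$, then $\alpha(d)$ is a continuous function of $u(p_1),\dots,u(p_l)$, and $l\le1/\eta$. By \eqref{mertens}, the sum over $d$ therefore tends to a finite sum of integrals against $\prod\dee v_i/v_i$, which does not depend on $g$. So the main terms for $\CA$ and $\CB$ have the same limit, and the lemma follows on letting $\eta\to0$.
\end{proof}

The second lemma bounds sums of multiplicative functions over $\CA$. We use the factorization argument familiar from Shiu's work \cite{shiu}, keeping track of the dependence on the function. For $\chi:(0,1]\to[0,\infty)$ put
\[
f_\chi(n)=\prod_{p\mid n}\chi(u(p)),\qquad
I(\chi)=\int_0^1\chi(v)e^{-Kv}\frac{\dee v}v+3\sup_{v\le\delta}\chi(v).
\]

\begin{lem}\label{lem:upper}
Let $\delta\le1/12$, $\CA\in\CS(\delta)$, $1\le K\le1/\delta$ and $1\le B\le e^{1/(16\delta)}$. Suppose that $|f|\le\int f_{\chi_\xi}\dee\nu(\xi)$, where $\nu$ is a finite positive measure and the $\chi_\xi$ are piecewise continuous functions with values in $[0,B]$, all independent of $x$. Then
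\[
\|f\|\ll \frac{B^3e^K}{\delta}\int e^{I(\chi_\xi)}\dee\nu(\xi).
\]
\end{lem}

\begin{proof}
We shall show, for a single function $\chi$ and every $\eta$, that
\begin{equation}\label{single}
\limsup_{x\to\infty}\,\langle f_\chi\rangle_\CA\ll B^3\delta^{-1}e^{K+I(\chi)}.
\end{equation}
Since $\langle f_\chi\rangle_\CA\le B^{1/\eta}\langle1\rangle_\CA$ is bounded uniformly in $\chi$, Fatou's lemma allows us to integrate \eqref{single} against $\nu$. Applying the result to both $\CA$ and $\CB$ gives the lemma.

Write a rough $n\in(x/2,x]$ as $p_1\cdots p_l$ with $p_1<\cdots<p_l$, and let $j$ be least such that $p_1\cdots p_j>x^{1-2\delta}$. Put $d=p_1\cdots p_{j-1}$ and $v_0=u(p_j)$. Then $d\le x^{1-2\delta}$, and $n/d$ has at most $1+2\delta/v_0$ prime factors.

If $v_0\ge\delta$, then $f_\chi(n)\le B^3f_\chi(d)$ and $n$ is counted by $S(d,\delta)$. Since $1\le e^{K(1-u(d))}$, we have
\[
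\sum_{d\le x,\ d\ \text{rough}}f_\chi(d)g(d)\le\exp\Big(K+\sum_{x^\eta\le p\le x}g(p)\chi(u(p))e^{-Ku(p)}\Big)\le e^{K+I(\chi)}+o(1).
\]
By \eqref{sifted}, these $n$ make an acceptable contribution to \eqref{single}.

Otherwise $w\le v_0<2w$, where $w=\delta/2^i$ for one of finitely many $i\ge1$. Now $f_\chi(n)\le B^{1+2\delta/w}f_\chi(d)$, and $n$ is counted by $S(d,w)$. Moreover $u(d)\ge1-3\delta\ge1/2$, and all prime factors of $d$ lie below $x^{2w}$. Using $1\le e^{(u(d)-1/2)/(2w)}$, we see that the sum of $f_\chi(d)g(d)$ over such $d$ is at most
\[
\exp\Big(-\frac1{4w}+\int_0^{2w}\chi(v)e^{v/(2w)}\frac{\dee v}v\Big)+o(1)\le e^{-1/(4w)+I(\chi)}+o(1).
\]
In the last step we used $2wK\le1$ and $\int_0^1(e^y-e^{-y})\dee y/y<3$. As $B^{2\delta/w}\le e^{1/(8w)}$, these $n$ contribute $\ll Bw^{-1}e^{-1/(8w)}e^{I(\chi)}$. The sum of this over $w$ is $\ll Be^{I(\chi)}$, which proves \eqref{single}.
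\end{proof}

\section{Proof of Proposition \ref{prop}}

Fix a smooth function $\psi$ that is supported on $[-1,3]$ and equals $1$ on $[0,2]$, and put
\[
R_m=\frac1{m!}\,\mu*\big(u^m\psi(u/\delta)\big).
\]
Let $W'$ be obtained from $W$ by replacing $E_{m_j}$ with $R_{m_j}$ whenever $m_j\ge2$. Making these replacements one at a time, we see from Lemma \ref{lem:typeI} that $\|W\|=\|W'\|$.

We say that $f$ has \emph{cost} $M$ and \emph{height} $B$ if it has a majorant as in Lemma \ref{lem:upper}, with $\chi_\xi\le B$ and $\int e^{I(\chi_\xi)}\dee\nu(\xi)\le M$. Since $f_\chi*f_{\chi'}=f_{\chi+\chi'}$ and $I$ is subadditive, costs multiply and heights add under convolution. We sort the factors of $W'$ into three kinds. In part (a) we take $\ell=0$, so that the third kind is absent.

\subsection{The factors with $m\ge2$}
By Fourier inversion and four integrations by parts,
\[
\frac{v^m\psi(v)}{m!}=\int_\R\phi_m(\xi)e^{i\xi v}\dee\xi,\qquad\text{where}\quad\phi_m(\xi)\ll(1+|\xi|)^{-4}
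\]
uniformly in $m$. Let $n_0$ be the product of the primes $p\mid n$ with $u(p)\le3\delta$. A divisor $b$ of $n$ with $\psi(u(b)/\delta)\ne0$ must divide $n_0$, and hence
\[
R_m(n)=\mu(n/n_0)\,\delta^m\int_\R\phi_m(\xi)\prod_{p\mid n_0}\big(e^{i\xi u(p)/\delta}-1\big)\dee\xi .
\]
Therefore
\begin{equation}\label{R-major}
|R_m|\le\delta^m\int_\R|\phi_m(\xi)|f_{\chi_\xi}\dee\xi,\qquad\text{where}\quad
\chi_\xi(v)=\begin{cases}\min(2,|\xi|v/\delta)&\text{if }v\le3\delta,\\ 1&\text{if }v>3\delta.\end{cases}
\end{equation}
Here
\begin{equation}\label{R-I}
I(\chi_\xi)\le\int_0^3\min(2,|\xi|y)\frac{\dee y}y+\int_{3\kappa}^\infty e^{-y}\frac{\dee y}y+6\le2\log(1+|\xi|)+\log\frac1\kappa+O(1).
\end{equation}
Thus, for a suitable $C_0\ge1$, any twist of $R_m$ has height $2$ and cost
\[
C_0\delta^m/\kappa\le K^{-m}(C_0\kappa)^{m-1}.
\]

\subsection{The unpaired factors with $m=1$}
Set aside $\ell$ copies of each of $E_1^{[t]}$ and $E_1^{[t']}$, and suppose that $a\ge1$ twists of $E_1$ remain. Their convolution is supported on products of $a$ primes, where it is at most $a!\prod_{p\mid n}u(p)$ in size. It is therefore majorized by $a!(Ka)^{-a}f_\chi$ with $\chi(v)=Kav$. Now $I(\chi)\le a+3a\kappa$ and $a!\le e\sqrt a\,(a/e)^a$. So this convolution has height $Ka$ and cost $e\sqrt K\,K^{-a}e^{3a\kappa}$.

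\subsection{The paired factors}
Suppose that $\ell\ge1$. The convolution of the $2\ell$ factors that were set aside is supported on products $n$ of $2\ell$ primes, where it equals
\[
\frac{\ell!^2}{2\pi}\int_0^{2\pi}e^{-i\ell\xi}\prod_{p\mid n}u(p)\big(e^{itu(p)}+e^{i\xi+it'u(p)}\big)\dee\xi .
\]
It is majorized by $\ell!^2(K\ell)^{-2\ell}$ times the average over $\xi$ of $f_\chi$, where $\chi(v)=K\ell v|1+e^{i\xi+i(t'-t)v}|$. Put $\tau=(t'-t)/K$, so that $|\tau|\ge1/10$. By the Cauchy--Schwarz inequality,
\[
\int_0^\infty e^{-y}|1+e^{i\xi+i\tau y}|\dee y\le\Big(2+\frac2{\sqrt{1+\tau^2}}\Big)^{1/2}\le2-\frac1{500}.
\]
Hence $I(\chi)\le2\ell-\ell/500+6\ell\kappa$. This convolution therefore has height $2K\ell$ and cost $e^2K\cdot K^{-2\ell}e^{6\ell\kappa-\ell/500}$.

\subsection{Combining the factors}
We have $\sum(m_j-1)=K-s$ and $a+2\ell\le K$. So $W'$ has height $2\delta^{-2}$ and cost
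\[
\ll K^{3/2}K^{-K}e^{3\kappa K}(C_0\kappa)^{K-s}e^{-\ell/500}.
\]
For small $\delta$ we may apply Lemma \ref{lem:upper} with $B=2\delta^{-2}$. Since $(K-1)!(e/K)^K\ll K^{-1/2}$ and $K\le1/\delta$, both parts of the proposition follow. \qed

\section{Monomial weights and the upper bound in Theorem \ref{thm-primes}}

In this section we prove a version of Theorem \ref{thm-almost} for monomials of high degree, which is enough to bound $U(\delta)$ from above. Let $P_k$ be the function that equals $u^k$ on the primes and vanishes elsewhere. For squarefree $n$,
\begin{equation}\label{generating}
\sum_{m\ge0}E_m(n)z^m=\prod_{p\mid n}\big(e^{zu(p)}-1\big).
\end{equation}
The right side is the exponential of $\sum_{k\ge1}P_kz^k/k!$ with respect to convolution. Taking logarithms, we find that
\begin{equation}\label{newton}
\frac{P_k}{(k-1)!}=\sum_{s=1}^k(-1)^{s-1}\frac ks\sum_{\substack{m_1+\cdots+m_s=k\\ m_j\ge1}}E_{m_1}*\cdots*E_{m_s}.
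\end{equation}
The absolute values of the coefficients of the terms with $s$ factors add up to $\frac ks\binom{k-1}{s-1}=\binom k{k-s}$.

Let $\se_m$ and $\ps_k$ denote the elementary symmetric polynomials and the power sums in a large number of variables $y_1,y_2,\dots$. The logarithm of $\sum\se_mz^m$ is $\sum(-1)^{k-1}\ps_kz^k/k$. Hence \eqref{newton} also holds with $\se_m$ in place of $E_m$, and $(-1)^{k-1}\ps_k$ on the left. In other words, the ring homomorphism defined by $\se_m\mapsto E_m$ sends $\ps_k$ to $(-1)^{k-1}P_k/(k-1)!$.

\begin{lem}\label{lem:symmetric}
Let $r\ge2$, and let $k_1,\dots,k_r$ be positive integers with sum $K$ and minimum $k$. Then $\ps_{k_1}\cdots\ps_{k_r}-\ps_K$ is a linear combination of products $\se_{m_1}\cdots\se_{m_s}$ with $m_j\ge1$, $\sum m_j=K$ and $s\le K-k$. The absolute values of the coefficients add up to at most $2^{K+1}$.
\end{lem}

\begin{proof}
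Expand the power sums as above, and collect like terms. The bound on the coefficients is then clear. Let $s$ be the largest number of factors in a product with a non-zero coefficient. Each $\se_m$ is linear in $y_1$, so the coefficient of $y_1^s$ in $\se_{m_1}\cdots\se_{m_s}$ is $\se_{m_1-1}\cdots\se_{m_s-1}$, evaluated at $y_2,y_3,\dots$. For different multisets $\{m_1,\dots,m_s\}$ these polynomials are linearly independent. Hence our combination has degree exactly $s$ in $y_1$. On the other hand, the terms $y_1^K$ cancel in $\ps_{k_1}\cdots\ps_{k_r}-\ps_K$, and what remains has degree at most $K-k$ in $y_1$.
\end{proof}

For $\bk=(k_1,\dots,k_r)$ as in the lemma, put
\[
D_\bk(\bv)=(K-1)!\prod_{i=1}^r\frac{v_i^{k_i}}{(k_i-1)!}.
\]
Dirichlet's integral gives $\CM(D_\bk)=1$. Let $F$ be a continuous function on $\Sigma_r$ such that $F(\bv)/(v_1\cdots v_r)$ is bounded, and let $F^\sharp(n)$ denote the inner sum in Theorem \ref{thm-almost}. By the prime number theorem, $\langle F^\sharp\rangle_\CB$ tends to $\CM(F)$ when we let $x\to\infty$ and then $\eta\to0$. Also $\langle P_0\rangle_\CA=\theta$ and $\langle P_0\rangle_\CB\to1$. We define the seminorm
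\[
\CE(F)=\big\|F^\sharp+(-1)^r\CM(F)P_0\big\|=\limsup_{\eta\to0}\ \limsup_{x\to\infty}\big|\langle F^\sharp\rangle_\CA-\theta_r\CM(F)\big|.
\]

On the rough integers in $(x/2,x]$, the image of $(K-1)!(\ps_{k_1}\cdots\ps_{k_r}-\ps_K)$ under our homomorphism is
\[
(-1)^{K-r}\big(D_\bk^\sharp+(-1)^rP_0\big)+o(1).
\]
Lemma \ref{lem:symmetric} and Proposition \ref{prop}(a) therefore show that
\begin{equation}\label{monomial}
\CE(D_\bk)\ll\delta^{-8}(2e^3)^K(C_0K\delta)^{\min k_i}\qquad\text{whenever}\quad C_0K\delta\le1.
\end{equation}

Now take $r=2$ and $k_1=k_2=k=\lfloor1/(8e^7C_0\delta)\rfloor$. Then \eqref{monomial} gives $\CE(D_\bk)\ll\delta^{-8}e^{-k}$. Since $\langle D_\bk^\sharp\rangle_\CA\ge0$ and $\theta_2=2-\theta$, we conclude that
\[
\limsup_{x\to\infty}\theta\le2+O(\delta^{-8}e^{-k}).
\]
This proves the upper bound in Theorem \ref{thm-primes}.

\section{Proof of Theorem \ref{thm-almost}: general weights}

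Put $K=\lfloor\kappa_0/\delta\rfloor$, where $\kappa_0>0$ is a constant that is sufficiently small in terms of $\eps$. Let $\CK$ be the set of integer vectors $\bk$ with $k_1+\cdots+k_r=K$ and $\min k_i\ge\eps K/2$. In this section constants may depend on $r$ and $\eps$, and $\delta$ is small in terms of $r$, $\eps$ and $\kappa_0$.

Suppose that $\bk\in\CK$, and that $\bj$ is a vector of non-negative integers with sum $|\bj|\le K$. Then \eqref{monomial} gives
\begin{equation}\label{shifted}
\CE(D_{\bk+\bj})\ll\delta^{-8}(2e^3)^{2K}(2C_0\kappa_0)^{\eps K/2}\le\delta^{-8}e^{-K}.
\end{equation}
In particular $\CE(D_\bk)\ll1$. Since $\theta$ is bounded by \eqref{classical}, and $a_n\ge0$, it follows that
\begin{equation}\label{trivial}
\CE(D_\bk G)\ll\max|G|\qquad\text{for all continuous $G$ and all $\bk\in\CK$.}
\end{equation}
We claim that
\begin{equation}\label{fourier}
\CE(D_\bk e^{i\bt\cdot\bv})\ll\delta^{-8}e^{-\eps K/4000}\qquad\text{for all $\bt\in\R^r$ and $\bk\in\CK$.}
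\end{equation}

\subsection{Low frequencies}
Suppose that $|t_i-t_j|\le K/10$ for all $i$ and $j$. Subtracting $t_r$ from each coordinate of $\bt$ multiplies our function by a constant of modulus $1$, so we may assume that $|t_i|\le K/10$ for all $i$. By Taylor's theorem,
\[
e^{i\bt\cdot\bv}=\sum_{|\bj|\le K}\frac{(i\bt)^\bj\bv^\bj}{\bj!}+O(e^{-K})\qquad(\bv\in\Sigma_r).
\]
We have $\bv^\bj D_\bk=\CM(\bv^\bj D_\bk)D_{\bk+\bj}$, and
\[
\sum_{\bj}\frac{|\bt^\bj|}{\bj!}\CM(\bv^\bj D_\bk)=\CM\big(D_\bk e^{\sum|t_i|v_i}\big)\le e^{K/10}.
\]
So \eqref{fourier} follows in this case from \eqref{shifted} and \eqref{trivial}.

\subsection{High frequencies}
Suppose now that $|t_1-t_2|>K/10$, say, and write $F_0=D_\bk e^{i\bt\cdot\bv}$. Then
\[
F_0^\sharp=(K-1)!\,\frac{P_{k_1}^{[t_1]}}{(k_1-1)!}*\cdots*\frac{P_{k_r}^{[t_r]}}{(k_r-1)!}+o(1).
\]
Expand each of the $r$ factors by \eqref{newton}. By Vandermonde's identity, the coefficients of the terms with $K-J$ factors in all have absolute values adding up to at most $(K-1)!\binom KJ$. In such a term, the indices $m\ge2$ add up to at most $2J$. Thus, if $J\le\eps K/8$, each of $E_1^{[t_1]}$ and $E_1^{[t_2]}$ occurs at least $\eps K/4$ times. We apply Proposition \ref{prop}(b) to these terms, and Proposition \ref{prop}(a) to the others. If $\kappa_0$ is small enough, this gives
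\begin{align*}
\|F_0^\sharp\|&\ll\delta^{-8}e^{3\kappa_0K}\Big((1+C_0\kappa_0)^Ke^{-\eps K/2000}+2^K(C_0\kappa_0)^{\eps K/8}\Big)\\
&\ll\delta^{-8}e^{-\eps K/4000}.
\end{align*}
This holds for every sequence in $\CS(\delta)$. For the sequence $1-\lambda(n)$ the left side is $|\CM(F_0)|$, which therefore obeys the same bound. Since $\|P_0\|\ll1$, we obtain \eqref{fourier} for $\CA$.

\subsection{Lipschitz weights}
Let $G$ be a function on $\Sigma_r$ that is bounded by $1$ and has Lipschitz constant at most $1$. Extend it to a function of $v_1,\dots,v_{r-1}$ with period $2\pi$ in each variable, and with maximum and Lipschitz constant $O(1)$. Its Fej\'er mean of order $T$ approximates it uniformly to within $O(T^{-1/2})$, and has $O(T^r)$ coefficients, each $O(1)$. By \eqref{trivial} and \eqref{fourier}, for $\bk\in\CK$ we have
\begin{equation}\label{lipschitz}
\CE(D_\bk G)\ll T^r\delta^{-8}e^{-\eps K/4000}+T^{-1/2}\ll e^{-c_1/\delta}
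\end{equation}
with some $c_1>0$, on choosing $T=\lceil e^{\eps K/(8000r)}\rceil$.

Finally, put
\[
Q(\bv)=\sum_{\bk\in\CK}\frac K{k_1\cdots k_r}D_\bk(\bv)=\sum_{\bk\in\CK}\binom K{k_1,\dots,k_r}v_1^{k_1}\cdots v_r^{k_r}.
\]
This is the probability that, in $K$ independent trials with outcome probabilities $v_1,\dots,v_r$, every outcome occurs at least $\eps K/2$ times. Hence $Q$ has Lipschitz constant $O(K)$, and Chebyshev's inequality gives $Q(\bv)\ge1/2$ when $\min v_i\ge\eps$. For $F$ as in Theorem \ref{thm-almost} we may therefore write $F=QG$, where $G=F/\max(Q,1/2)$ is bounded by $2$ and has Lipschitz constant $O(K)$. From \eqref{lipschitz} we conclude that
\[
\CE(F)\ll K^{r+2}e^{-c_1/\delta}.
\]
When $\eta<\eps$, the left side of the formula in Theorem \ref{thm-almost} is $\langle F^\sharp\rangle_\CA+o(1)$, by \eqref{ax3}. The theorem follows. \qed

\section{The lower bound in Theorem \ref{thm-primes}}

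We construct a bounded multiplicative function that resembles $\lambda$ and is supported on integers without small prime factors. In this section and the next, $\star$ denotes additive convolution on $[0,\infty)$, and $\iota$ denotes the unit mass at $0$.

Let $L\ge2$ and $\alpha=\delta/(3L)$. Let $\rho$ be Dickman's function, so that $\rho=1$ on $[0,1]$ and $y\rho'(y)=-\rho(y-1)$ for $y>1$. Define
\[
\sigma_0(v)=\frac{\rho(v/\alpha-1)}v\,1_{v>\alpha},\qquad\sigma(v)=\sigma_0(v)1_{v\le L\alpha},\qquad
\chi(v)=v\sum_{m\ge1}\frac{\sigma^{\star m}(v)}m .
\]
Define $\chi_0$ in the same way from $\sigma_0$. These series are finite on bounded intervals. Note that $\int_y^\infty\sigma_0=\rho(y/\alpha)$ for $y\ge0$. The function $\chi$ vanishes on $[0,\alpha]$, has bounded variation on $[0,1]$, and is continuous at $1$. Multiplication by $v$ is a derivation for $\star$, and so
\begin{equation}\label{renewal}
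\chi=(v\sigma)\star\sum_{m\ge0}\sigma^{\star m},
\end{equation}
and similarly for $\chi_0$.

\begin{lem}\label{lem:chi}
Let $\delta$ be sufficiently small. Then $0\le\chi\le1$. If $L=2$, then $\chi(1)\ge e^{-O(1/\delta)}$. If $L=\log(1/\delta)$, then $\chi(1)\ge1/2$.
\end{lem}

\begin{proof}
By \eqref{renewal}, $\chi_0$ is the unique locally bounded solution of $\chi_0-\chi_0\star\sigma_0=v\sigma_0$. The function $1_{v>\alpha}$ solves this equation, because $1-\int_0^{v-\alpha}\sigma_0=\rho(v/\alpha-1)$ for $v>\alpha$. Thus $\chi_0=1_{v>\alpha}$, and $0\le\chi\le\chi_0\le1$.

If $L=2$, then $\sigma$ is at least half of the uniform probability density on $(\alpha,2\alpha]$. Let $m$ be the integer nearest to $2/(3\alpha)$. The local limit theorem gives $\sigma^{\star m}(1)\gg2^{-m}\alpha^{-1}m^{-1/2}$, which proves the second assertion.

For the last assertion, note that $\sigma_0^{\star m}-\sigma^{\star m}\le m(\sigma_0-\sigma)\star\sigma_0^{\star(m-1)}$. Also $\sigma_0\le v\sigma_0/\alpha$, so that $\sum_{m\ge1}\sigma_0^{\star m}\le\chi_0/\alpha\le1/\alpha$. Hence
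\[
1-\chi(1)\le\sigma_0(1)+\frac1\alpha\int_0^\infty(\sigma_0-\sigma)\le\frac{2\rho(L)}\alpha .
\]
Since $\rho(L)\le1/\Gamma(L+1)$, this is at most $1/2$ when $L=\log(1/\delta)$.
\end{proof}

Let $h$ be the completely multiplicative function with $h(p)=-\chi(u(p))$. Then $h=\lambda|h|$ and $|h|\le1$. If $n\le x$ and $h(n)\ne0$, then $\Omega(n)\le1/\alpha$.

\begin{lem}\label{lem:h}
For $j\in\{1,2\}$, $A>0$ and $x^\delta\le y\le x$, we have
\[
\sum_{y/2<n\le y}j^{\Omega(n)}h(n)\ll_{A,\delta,L}\frac y{(\log x)^A}.
\]
\end{lem}

\begin{proof}
Only integers with at most $1/\alpha$ prime factors, all exceeding $x^\alpha$, contribute. Those with a repeated prime factor give $O_\alpha(yx^{-\alpha})$. We evaluate the sum over products of $l$ primes by partial summation, using the prime number theorem with the classical error term. This replaces a sum over primes $p=x^v$ by an integral against $x^v\dee v/v$, with an acceptable error. Writing $\varphi(v)=\chi(v)/v$, we obtain the main term
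\[
\int_{y/2<x^v\le y}x^v\sum_{l\ge1}\frac{(-j)^l}{l!}\varphi^{\star l}(v)\dee v .
\]
By definition, $-\varphi$ is the logarithm of $\iota-\sigma$ with respect to $\star$. So the inner sum equals $(\iota-\sigma)^{\star j}-\iota$. This is supported on $[0,2\delta/3]$, and the main term vanishes for large $x$.
\end{proof}

The same bound holds for $\lambda$, by the prime number theorem. All three functions are bounded and completely multiplicative, so we may apply these bounds with $y=x/d$ to their sums over the multiples of $d\le x^{1-\delta}$. It follows that any non-negative sequence
\begin{equation}\label{examples}
a_n=1+b_0\lambda(n)+b_1h(n)+b_22^{\Omega(n)}h(n)\qquad(x/2<n\le x)
\end{equation}
with fixed coefficients $b_i$ lies in $\CS(\delta)$, with $X=x/2$ and $g(d)=1/d$. Indeed, the sum in \eqref{ax2} is then $O(x/(\log x)^A)$ for every $A$.

Now take $L=2$ and $b=2^{-1/\alpha}=2^{-6/\delta}$, and let
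\[
a_n=1-\lambda(n)-b\big(4-2^{\Omega(n)}\big)h(n).
\]
If $\Omega(n)$ is even, then $a_n=b(2^{\Omega(n)}-4)|h(n)|\ge0$. If $\Omega(n)$ is odd, then $a_n\ge2-b\,2^{\Omega(n)}|h(n)|\ge1$. So this sequence lies in $\CS(\delta)$. On the primes it equals $2+2b\chi(1)+o(1)$. By Lemma \ref{lem:chi},
\[
U(\delta)\ge2+2b\chi(1)\ge2+e^{-C/\delta},
\]
and the proof of Theorem \ref{thm-primes} is complete. \qed

\section{Proof of Theorem \ref{thm-Lambda}}

For the lower bound, take $L=\log(1/\delta)$ and $a_n=1+h(n)$, which is non-negative and of the form \eqref{examples}. Integers with a repeated prime factor are again negligible, and the argument of Lemma \ref{lem:h} gives
\begin{align*}
\sum_{x/2<n\le x}h(n)\mu^2(n)\Lambda_k(n)&=\sum_{x/2<dm\le x}\mu(d)h(d)h(m)(\log m)^k+o(x)\\
&=-(\log x)^k\int_{x/2<x^v\le x}x^v\Big((v^k\sigma)\star\sum_{m\ge0}\sigma^{\star m}\Big)(v)\dee v+o(x).
\end{align*}
Here the variable $d$ contributes the exponential of $\varphi$, which is $\sum\sigma^{\star m}$, and the other variable contributes $v^k(\iota-\sigma)=-v^k\sigma$. Since $v^k\sigma\ge\alpha^{k-1}v\sigma$, the convolution in the integral is at least $\alpha^{k-1}\chi(v)$, by \eqref{renewal}. The prime number theorem also gives $\sum_{x/2<n\le x}\mu^2(n)\Lambda_k(n)\sim\frac12kx(\log x)^{k-1}$. By Lemma \ref{lem:chi} we conclude that $T_k(\delta)\ge\alpha^{k-1}/(2k)$, as required.

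For the upper bound, let $\CA\in\CS(\delta)$. By \eqref{generating}, $E_k(n)$ vanishes unless $\omega(n)\le k$, and taking $z=1$ there shows that $0\le E_k(n)\le e\prod_{p\mid n}u(p)$ for $n\le x$. We first dispose of the squarefree $n$ that have a prime factor below $x^\eta$, where $\eta<1/(4k)$. Let $d$ be the product of the prime factors of $n$ below $x^{1/(4k)}$, so that $d\le x^{1/4}$. We apply \eqref{linear} with $z=x^{1/(4k)}$ and $s=k$. The contribution of these $n$ to $\sum a_nE_k(n)$ is
\[
\ll_k\frac{HX}{\log x}\sum_{d}\prod_{p\mid d}\frac{u(p)g(p)}{1-g(p)}+\sum_{q\le x^{1/2}}\mu^2(q)|\Delta_q|\prod_{p\mid q}(1+u(p)),
\]
where $d$ runs over the squarefree integers up to $x^{1/4}$ with a prime factor below $x^\eta$. The last product is at most $e$. By \eqref{ax1} and \eqref{ax2}, the total is $\ll_k(\eta+o(1))HX/\log x$. The same bound applies to $\CB$. Letting $\eta\to0$, we see that it suffices to prove that $\|E_k\|\ll\delta^{k-1}$.

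By Lemma \ref{lem:typeI} we have $\|E_k\|=\|R_k\|$, and $R_k$ has the majorant \eqref{R-major}. Since $\CS(\delta)\subset\CS(1/12)$, we may apply Lemma \ref{lem:upper} with $1/12$ in place of $\delta$, and with $K=1$ and $B=2$. As in \eqref{R-I}, we have $I(\chi_\xi)\le2\log(1+|\xi|)+\log(1/\delta)+O(1)$. Hence
\[
\|R_k\|\ll\delta^{k-1}\int_\R|\phi_k(\xi)|(1+|\xi|)^2\dee\xi\ll\delta^{k-1},
\]
which proves Theorem \ref{thm-Lambda}. \qed

\end{document}
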